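\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wk}{\mathrm{wk}}

\begin{document}

\begin{center}
{\Large\textbf{A Gauss--Kuzmin--L\'evy theorem for best Diophantine approximations in higher dimensions with an application to residue classes}}

\vspace{6mm}

{\footnotesize \textbf{Keywords:} best approximations, Gauss--Kuzmin problem, space of lattices,\\ exponential mixing, spectral gap, local limit theorem}
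\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}

\begin{abstract}
Consider the best approximations $(p_k,q_k)$ to a random $m\times n$ matrix, where $m+n\ge3$. We prove that the suitably normalized $k$th best approximation has a limit distribution, and that the convergence is exponentially fast. This covers the residue of $(p_k,q_k)$ modulo a fixed integer, the approximation coefficients and the ratio of consecutive errors, and it solves Gauss's problem in all higher dimensions. We also prove that the first return map of Cheung and Chevallier, the higher dimensional substitute for the Gauss map, is exponentially mixing. As an application, we obtain a local limit theorem with nondegenerate covariance for the number of best approximations in each residue class. The main tool is a spectral gap for the diagonal flow on the space of lattices which tolerates discontinuous weights.
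\end{abstract}

\section{Introduction}

The metric theory of continued fractions began with a question of Gauss. Let $p_k/q_k$ be the convergents to a random number $\theta\in[0,1]$, and let $r_k=|p_k-\theta q_k|$. Then $r_k/r_{k-1}$ is the $k$th iterate of the Gauss map at $\theta$, and Gauss asked how fast $\PP(r_k/r_{k-1}\le x)$ tends to $\log_2(1+x)$. Kuzmin obtained the rate $e^{-\kappa\sqrt k}$ and L\'evy an exponential rate, see \cite{IK}. Sz\"usz \cite{SZ} and Borda \cite{BO} extended L\'evy's theorem to the residues of the convergents modulo a fixed integer. Borda derived limit theorems for these residues, and asked about their higher dimensional analogues.

In higher dimensions the convergents are replaced by best approximations. Fix $m,n\ge1$ with $d=m+n\ge3$, and fix norms on $\R^m$ and $\R^n$ with semialgebraic unit balls, such as the Euclidean or the supremum norm. We write vectors of $\R^d$ as $v=(x,y)$ with $x\in\R^m$, $y\in\R^n$, and put $|v|=\max\{\|x\|,\|y\|\}$. A nonzero vector $(x,y)$ of a lattice is \emph{minimal} if no nonzero lattice vector $(x',y')$ satisfies $\|x'\|\le\|x\|$ and $\|y'\|\le\|y\|$ with at least one strict inequality. Among minimal vectors with the same $\|x\|$ and $\|y\|$ we keep only the one for which $(y,x)$ is lexicographically largest. We order the minimal vectors by increasing $\|y\|$.

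For $\theta\in\R^{m\times n}$ and $t\in\R$, let
\[ u(\theta)=\begin{pmatrix}I_m&-\theta\\0&I_n\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{nt}I_m&0\\0&e^{-mt}I_n\end{pmatrix}. \]
For a.e.\ $\theta$, the minimal vectors of $\Lambda_\theta=u(\theta)\Z^d$ form an infinite sequence $v_k=(p_k-\theta q_k,q_k)$, $k\ge0$, with $q_0=0$. Apart from finitely many initial terms, the $(p_k,q_k)$ are the usual best approximations to $\theta$ \cite{CC}. Let $r_k=\|p_k-\theta q_k\|$. Fix a modulus $M\ge1$, let $V=\{c\in\Z_M^d:\gcd(c,M)=1\}$, and let $c_k\in V$ be the residue of $(p_k,q_k)$. Define $t_k$ by $e^{dt_k}=\|q_k\|/r_{k-1}$, so that $a_{t_k}v_{k-1}$ and $a_{t_k}v_k$ have the same length, and set
\[ D_k=(a_{t_k}v_{k-1},\,a_{t_k}v_k,\,c_{k-1},\,c_k)\in\R^{2d}\times V^2 . \]
The ratios $r_k/r_{k-1}$ and $\|q_{k-1}\|/\|q_k\|$, the approximation coefficients $\|q_k\|^nr_k^m$ and $\|q_k\|^nr_{k-1}^m$, and the direction of $p_k-\theta q_k$ are all semialgebraic functions of $D_k$.

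Best approximations are not produced by a unimodular continued fraction algorithm \cite{LA}, and their statistics have been studied through the flow $a_t$ instead. Cheung and Chevallier \cite{CC} proved the L\'evy--Khintchine and the Doeblin--Lenstra laws in this way. Shapira and Weiss \cite{SW} and Aggarwal and Ghosh \cite{AG1} treated general norms, directions and congruence conditions. More recently, Aggarwal and Ghosh \cite{AG2,AG3} obtained error terms and central limit theorems. All these results concern sums or averages over $k$. They do not give the distribution of the $k$th best approximation itself, and to our knowledge even the existence of a limit was not known.

We now state the main result. Throughout, $\theta$ is a random element of $[0,1]^{m\times n}$ with a Lipschitz density. The \emph{complexity} of a semialgebraic set is a bound for the number and the degrees of the polynomials defining it.

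\begin{thm}\label{main} There exist a probability measure $\nu$ on $\R^{2d}\times V^2$ and a constant $\tau>0$, depending only on $m,n,M$ and the norms, such that for every semialgebraic set $A\subseteq\R^{2d}\times V^2$,
\[ \PP(D_k\in A)=\nu(A)+O(e^{-\tau k}). \]
The implied constant depends on $A$ only through its complexity. Under $\nu$, each of the last two coordinates is uniformly distributed on $V$.
\end{thm}

\noindent In particular, for every $c\in V$,
\[ \PP\big((p_k,q_k)\equiv c \pmod M\big)=\frac1{|V|}+O(e^{-\tau k}), \]
and there is a distribution function $F$ such that, uniformly in $x$,
\[ \PP(r_k/r_{k-1}\le x)=F(x)+O(e^{-\tau k}). \]
The same holds for the other quantities listed above. By approximation in $L^1$, the convergence holds without a rate for an arbitrary density. The assumption $d\ge3$ is necessary in Theorem \ref{main}, as the sign of $p_k-\theta q_k$ alternates when $d=2$. Part of the proof is to show that no periodicity of any kind survives in higher dimensions.

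Our second result concerns the underlying dynamical system. Let $G=\mathrm{SL}(d,\R)$, let $\Gamma$ be the principal congruence subgroup of level $M$, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$. A point $\Lambda=g\Gamma$ is a lattice $g\Z^d$ in which each vector $gz$ is marked by the residue of $z$. We regard $\Lambda_\theta$ as the point $u(\theta)\Gamma$. Let $\lambda_1(\Lambda)$ be the length of a shortest nonzero vector, and let
\[ S=\{\Lambda\in X : t\mapsto\lambda_1(a_t\Lambda)\text{ has a local maximum at }t=0\}. \]
Let $\cR$ be the first return map of the flow to $S$, and $\nu_S$ the invariant probability measure induced by $\mu$. For $M=1$ this is, up to a null set, the system introduced in \cite{CC} in place of the natural extension of the Gauss map. Lipschitz continuity on $X$ refers to a right-invariant Riemannian metric on $G$.

\begin{thm}\label{mixing} There exists $\tau>0$ such that for all bounded Lipschitz functions $f,h$ on $X$,
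\[ \int_S(f\circ\cR^k)\,h\dd\nu_S=\int_Sf\dd\nu_S\int_Sh\dd\nu_S+O(e^{-\tau k}). \]
The implied constant is proportional to the product of the bounded Lipschitz norms of $f$ and $h$. In particular, $\cR$ is mixing.
\end{thm}

Mixing of the flow does not imply these theorems. The index $k$ counts visits to $S$, so the flow has to be weighted by $z^{N}$, where $N$ is the number of visits. This weight is discontinuous, $X$ is not compact, and the flow has neutral directions transverse to its orbits. The key ingredient is Theorem \ref{gap} below, which provides a Hilbert space on which the flow has a spectral gap and such weights act boundedly. Its proof exploits the non-commutativity of the stable and unstable directions, in the spirit of Dolgopyat \cite{DO} and Tsujii \cite{TS}. The treatment of discontinuities by interpolation and Strichartz's theorem follows an idea of Baladi and Gou\"ezel \cite{BG}. Periodicity is excluded using closed paths of stable and unstable segments, a device going back to Katok and Kononenko \cite{KK}. The closest results on homogeneous flows that we know of are those of Dong and Qiao \cite{DQ1,DQ2}, who prove local limit theorems and exponential mixing of time changes for smooth functions on compact quotients.

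The application to residue classes is stated in Section \ref{application}. Section \ref{lattices} collects facts about the space of lattices. Aperiodicity and the spectral gap are established in Sections \ref{aperiodicity} and \ref{operators}, and Theorems \ref{main}--\ref{llt} are proved in Sections \ref{sequence} and \ref{limitlaws}.

\section{An application to residue classes}\label{application}

Let $M\ge2$. Shapira and Weiss \cite{SW} proved a strong law of large numbers for the number of best approximations in a given residue class, and Borda \cite{BO} asked for the corresponding central limit theorem. We prove its local form, jointly for all classes. Fix $c_*\in V$, let $V'=V\setminus\{c_*\}$, and define
\[ Z_k=\big(|\{1\le j\le k:c_j=c\}|\big)_{c\in V'}\in\Z^{V'} . \]

\begin{thm}\label{llt} There is a nondegenerate centered Gaussian density $\mathfrak g$ on $\R^{V'}$, not depending on the density of $\theta$, such that
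\[ \sup_{\ell\in\Z^{V'}}\left|k^{|V'|/2}\,\PP(Z_k=\ell)-\mathfrak g\left(\frac{\ell-(k/|V|)(1,\dots,1)}{\sqrt k}\right)\right|\to0\quad\text{as }k\to\infty. \]
\end{thm}

\noindent Consequently, for every $f:V\to\R$ with mean $\bar f$,
\[ \frac{\sum_{j=1}^kf(c_j)-k\bar f}{\sqrt k}\overset{d}{\to}\mathcal N(0,\sigma_f^2), \]
and $\sigma_f>0$ unless $f$ is constant. We do not treat the law of the iterated logarithm, which is also asked for in \cite{BO}.

\begin{remark} Nondegeneracy does not extend to functions of two consecutive residues, since the sum of $f(c_j)-f(c_{j-1})$ telescopes. The same example shows that the criterion for zero variance conjectured in \cite{BO} for $d=2$ has to be modified.
\end{remark}

\section{The space of lattices}\label{lattices}

From now on $C$ and $\kappa$ denote large and small positive constants which may change from line to line. Let $U^+=\{u(\theta)\}$, let $U^-$ be its transpose, and let $B_\delta\subset G$ be the ball of radius $\delta$ around the identity. The group $G$ acts unitarily on $L^2(X)$ by $\pi(g)f=f\circ g^{-1}$, and we identify elements of its Lie algebra with the corresponding skew-adjoint operators. Fix a basis $Y_1,Y_2,\dots$ of the Lie algebra consisting of nilpotent matrices, and let $\|f\|_{H^1}^2=\|f\|_2^2+\sum_i\|Y_if\|_2^2$. We use the decay of matrix coefficients in the form
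\begin{equation}\label{decay}
\left|\langle\pi(g)f,h\rangle-\int f\dd\mu\int\bar h\dd\mu\right|\ll\|g\|^{-\kappa}\|f\|_{H^1}\|h\|_{H^1}.
\end{equation}
With Sobolev norms of higher order this is in \cite[Section 3]{KM2}, and \eqref{decay} follows by mollifying $f$ and $h$.

Fix a large $T$, to be chosen in Section \ref{gapsection}, and put $a=a_T$ and $b=e^{dT}\ge2$. Then $au(s)a^{-1}=u(bs)$, while conjugation by $a$ contracts $U^-$. Constants may depend on $T$, except in Lemma \ref{average} and in the choice of $T$.

The function $\log\lambda_1(a_t\Lambda)$ is bounded above by Minkowski's theorem, and is piecewise linear with slopes $-m$ and $n$. Each minimal vector is a shortest vector between two consecutive local maxima. The maximum which separates consecutive minimal vectors $v=(x,y)$ and $v'=(x',y')$ occurs when
\begin{equation}\label{time}
e^{dt}=\|y'\|/\|x\| .
\end{equation}
We call $v$ and $v'$ the \emph{incoming} and the \emph{outgoing} vector of this visit to $S$. For $\Lambda\in S$, let $D(\Lambda)$ consist of these two vectors and their residues, and let $c(\Lambda)$ be the residue of the outgoing one. Thus $D_k=D(a_{t_k}\Lambda_\theta)$.

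For $\Lambda\in X$, let $\Lambda^{(1)},\Lambda^{(2)},\dots$ be the successive points at which $(a_t\Lambda)_{t>0}$ meets $S$. By ergodicity there are infinitely many for a.e.\ $\Lambda$. Let $N(\Lambda)$ be the number of visits with $0<t\le T$, and define the \emph{itinerary}
\[ \cI(\Lambda)=\big(c(\Lambda^{(1)}),\dots,c(\Lambda^{(N(\Lambda))})\big). \]
For a function $f$ on $S$ let $f_k(\Lambda)=f(\Lambda^{(k)})\one_{\{k\le N(\Lambda)\}}$. The induced measure is given by
\begin{equation}\label{induced}
\int_Sf\dd\nu_S=\frac1\gamma\sum_{k\ge1}\int_Xf_k\dd\mu,\qquad\gamma=\int_XN\dd\mu .
\end{equation}
We let $\nu$ be the image of $\nu_S$ under $D$. The right action of $\mathrm{SL}(d,\Z)$ on $X$ preserves $\mu$, fixes the underlying lattices and permutes the residues transitively. Hence both residues are uniformly distributed under $\nu$.

A Borel map $w$ from $X$ to a finite set is called \emph{tame} if for every $C$ the level sets of $g\mapsto w(g\Lambda)$ on $\{g\in G:\|g\|\le C\}$ are semialgebraic, with complexity bounded independently of $\Lambda$. A function on $S$ is \emph{admissible} if it is either the restriction of a function of bounded Lipschitz norm at most $1$, or of the form $\one_A\circ D$ with $A$ semialgebraic. Finally, let
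\[ \|h\|_*=\|h\|_2+\sup_{0<\delta\le1}\ \sup_{g\in B_\delta}\delta^{-1/2}\|h\circ g-h\|_2 . \]
Note that $\|h\|_*\ll\|h\|_{H^1}$.

\begin{lem}\label{tame} \hspace{1mm}
\begin{enumerate}
\item[(i)] The function $N$ is bounded. The itinerary $\cI$ is tame, and so is $f_k$ if $f=\one_A\circ D$ with $A$ semialgebraic.
\item[(ii)] If $w$ is tame, then $E_\delta(w)=\{\Lambda:w\text{ is not constant on }B_\delta\Lambda\}$ has measure $O(\delta)$.
\item[(iii)] Tame functions have finite norm $\|\cdot\|_*$, and $\|f_k\|_*\ll1$ for admissible $f$.
\end{enumerate}
\end{lem}

\begin{proof} \textbf{(i)} Suppose that $a_tg$ maps $v\in\Lambda$ to a shortest vector of $a_tg\Lambda$ for some $\|g\|\le C$ and $-T\le t\le2T$. Then $|v|\ll\lambda_1(\Lambda)$. Distinct lattice points are at least $\lambda_1(\Lambda)$ apart, so there are $O(1)$ such vectors. They determine the visits of $g\Lambda$ to $S$ in $(0,T]$, together with the incoming and outgoing vectors. The conditions involved are first order formulas in $g$ and $e^t$, in which the coordinates of these vectors are parameters. By the Tarski--Seidenberg theorem, $\{\|g\|\le C\}$ splits into $O(1)$ semialgebraic pieces of bounded complexity, on each of which $N(g\Lambda)$ is constant and the incoming and outgoing vectors come from fixed vectors of $\Lambda$. The conditions $D\in A$ are of the same kind.

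\noindent\textbf{(ii)} The boundary of a semialgebraic set of bounded complexity lies in an algebraic hypersurface of bounded degree. By Wongkew's theorem \cite{WO},
\begin{equation}\label{tube}
\begin{gathered}\text{the $\delta$-neighborhood of such a hypersurface occupies}\\ \text{a proportion $O(\delta/r)$ of any ball of radius $r$.}\end{gathered}
\end{equation}
Working in a semialgebraic chart around the identity, we see that for every $\Lambda$ the proportion of $g$ in a fixed small ball with $g\Lambda\in E_\delta(w)$ is $O(\delta)$. Now integrate over $\Lambda$.

\noindent\textbf{(iii)} For tame functions this follows from (ii). On each piece found in (i), the visiting time \eqref{time} is a uniformly Lipschitz function of $g$, because $\|x\|\asymp|v|$ and $\|y'\|\asymp|v'|$. For Lipschitz $f$, the argument in (ii) therefore shows that $f_k\circ g-f_k=O(\delta)$ outside a set of measure $O(\delta)$ whenever $g\in B_\delta$.
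\end{proof}

\section{Aperiodicity}\label{aperiodicity}

For a function $\xi$ from $V$ to $\R$ or to $\R/2\pi\Z$, let $\Phi_\xi(\Lambda)=\sum_{k\le N(\Lambda)}\xi(c(\Lambda^{(k)}))$. This section proves the following fact, which fails for $d=2$.

\begin{prop}\label{aperiodic} If $\Phi_\xi=H\circ a-H+\mathrm{const}$ a.e.\ with a measurable function $H$, then $\xi=0$.
\end{prop}

We first show that small stable displacements rarely change the distant future, even inside a ball as small as the displacement.

\begin{lem}\label{stable} Fix $\Lambda_0\in X$. There exist $\delta_0,j_0$ such that for all $\delta\le\delta_0$, $j\ge j_0$ and $u\in U^-\cap B_\delta$, the proportion of $g\in B_\delta$ with $\cI(a^jug\Lambda_0)\ne\cI(a^jg\Lambda_0)$ is $O(e^{-\kappa j})$. The same holds with $U^+$ and $a^{-j}$ in place of $U^-$ and $a^j$.
\end{lem}

\begin{proof} For an $n\times n$ matrix $B$ with $\|B-I\|\le\delta$, let $z_B=\mathrm{diag}((\det B)^{-1/m}I_m,B)$. By Fubini's theorem it is enough to fix $\Lambda\in B_{C\delta}\Lambda_0$, and to bound the proportion of $B$ for which $\cI(a^juz_B\Lambda)\ne\cI(a^jz_B\Lambda)$.

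As in Lemma \ref{tame}, both itineraries are determined by a set of $O(1)$ vectors of $\Lambda$ which does not depend on $B$. These vectors satisfy $\|x\|\ll e^{-njT}$. Since $\Lambda$ stays in a compact set, there is $\kappa_0>0$ such that for large $j$ these vectors, and their nonzero sums and differences, all have $\|y\|\ge\kappa_0$. The element $u$ fixes their $x$-parts and moves their $y$-parts by $O(\eta)$, where $\eta=\delta e^{-njT}$. By \eqref{time}, the itineraries therefore agree unless one of the following holds for two of these vectors $v=(x,y)$, $v'=(x',y')$:
\begin{enumerate}
\item[(a)] $\|By\|-\|By'\|=O(\eta)$ and $v\ne\pm v'$;
\item[(b)] the first coordinate of $By$ is $O(\eta)$;
\item[(c)] $\|By\|-e^{dt}(\det B)^{-1/m}\|x'\|=O(\eta)$ with $t=jT$ or $t=(j+1)T$.
\end{enumerate}
We show that each holds for a proportion $O(\eta/\delta)$ of the matrices $B$. For (b) this is clear, as $\|y\|\ge\kappa_0$. In (c), the function $\log\|By\|+\frac1m\log\det B$ is confined to an interval of length $O(\eta)$, and its derivative in the radial direction is $\asymp1$.

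For (a), write $y'=\beta y+y^\perp$ with $\|y^\perp\|=\mathrm{dist}(y',\R y)$. If $\|y^\perp\|\le\kappa_0/10$, then $\|y'\pm y\|\ge\kappa_0$ gives $\big||\beta|-1\big|\,\|y\|\ge9\kappa_0/10$, and (a) is impossible. Otherwise take a linear functional $\ell$ of norm $1$ with $\ell(y)=0$ and $\ell(y')=\|y^\perp\|$. Move $B$ in the direction of the matrix $(y'/\|y'\|)\otimes\ell$. Then $By$ is constant. By the triangle inequality, $\|By'\|$ increases at a rate at least $\|y^\perp\|/2$ as long as $B$ is close to $I$. This proves the bound for (a).

For $U^+$ we exchange the roles of $x$ and $y$. Case (b), which accounts for the choice of sign, does not arise there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{aperiodic}] Assume first that $m\ge2$.

\medskip\noindent\textbf{Step 1: a special lattice.} In a plane in $\R^m$, choose unit vectors $e,e'$ maximizing $|\det(e,e')|$. Then
\begin{equation}\label{auerbach}
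\|\beta e+\beta'e'\|\ge\max\{|\beta|,|\beta'|\}.
\end{equation}
We can also arrange that $\|e\pm e'\|>1$. Indeed, by maximality $e+e'$ and $e-e'$ are not both unit vectors. If, say, $\|e+e'\|=1$, then replacing $e$ by the unit vector $e+\varepsilon e'$ with a small $\varepsilon>0$ gives a maximizing pair with the required property. Choose a rational $0<r<1$ with $\|re\pm e'\|>1$, and a unit vector $e''\in\R^n$ with positive first coordinate. Consider the group generated by
\[ v=(e',0),\qquad w=(e,e''),\qquad v'=(-re,e''). \]
Its elements are $(\beta e+\beta'e',le'')$ with $\beta',l\in\Z$ and $\beta\in l+(1+r)\Z$. From \eqref{auerbach} we read off two facts.
\begin{enumerate}
\item[(A)] The only nonzero elements of length at most $1$ are $\pm v,\pm w,\pm v'$.
\item[(B)] For each $l$ there is at most one element with $\|x\|\le r$.
\end{enumerate}
Since $r$ is rational, there are nonzero elements with $x=0$. Let $v''$ be the one with the smallest $l>0$. Extend the group to a lattice $\Lambda_0$ by adding a very sparse lattice in a complementary subspace, so that all new vectors are longer than $v''$ and $v$. Scalar multiplication affects neither minimal vectors nor visiting times, so we may treat $\Lambda_0$ as unimodular. As $w$ is primitive, we can mark $\Lambda_0$ so that $w$ has any prescribed residue $c\in V$.

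Let $R$ be large. The only shortest vectors of $a^{-R}\Lambda_0$ and $a^R\Lambda_0$ come from $\pm v$ and $\pm v''$, respectively. For $\Lambda$ close to $\Lambda_0$, keep the same names for the perturbed vectors. Then
\[ \Sigma(\Lambda)=\sum_{-R\le j<R}\Phi_\xi(a^j\Lambda) \]
is the sum of $\xi$ over the residues of the minimal vectors after $v$, up to and including $v''$. By (A), the vector $v'$ is minimal, and only $w$ can be minimal between $v$ and $v'$. It is minimal exactly when
\begin{equation}\label{corner}
\|x_w\|<\|x_v\|\quad\text{and}\quad\|y_w\|<\|y_{v'}\| .
\end{equation}
By (B), the finitely many candidates from $v'$ to $v''$ have, up to sign, well separated values of $\|y\|$. Their signs are also stable. A small element of $U^-$ fixes all $x$-parts, so it does not change their contribution. Thus \emph{under a small element of $U^-$, the change of $\Sigma$ is $\xi(c)$ times the change of the indicator of \eqref{corner}}.

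\medskip\noindent\textbf{Step 2: a closed path.} Let $e_*=e+e'/2$. By \eqref{auerbach} and the triangle inequality, for small $\sigma$ the number $\|e+\sigma e_*\|-1$ has the sign of $\sigma$ and absolute value at least $|\sigma|/2$. Choose linear functionals with $\ell(e)=1$, $\ell(e_*)=0$ and $\ell'(e'')=1$, and define
\[ Y^+(x,y)=(\ell'(y)e_*,0),\qquad Y^-(x,y)=(0,\ell(x)e''),\qquad Z=Y^+Y^- . \]
All other products of two of these three matrices vanish. Consider matrices $I+\sigma Y^++\sigma'Y^-+\sigma''Z$. Left multiplication by $I+tY^+\in U^+$ adds $t$ to $\sigma$ and $t\sigma'$ to $\sigma''$. Left multiplication by $I+tY^-\in U^-$ adds $t$ to $\sigma'$. Start with $\sigma''=0$, and let $(\sigma,\sigma')/\delta$ run through
\[ (3,1),\ (-1,1),\ (-1,-1),\ (1,-1),\ (1,3),\ (3,3),\ (3,1). \]
The total change of $\sigma''$ is $(-4-2+6)\delta^2=0$. We obtain a closed path $g_0,g_1,\dots,g_6=g_0$ in $G$ whose steps $g_{i+1}g_i^{-1}$ lie alternately in $U^+$ and $U^-$, and along which $\sigma''=O(\delta^2)$.

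Let $g\in B_{\varepsilon\delta}$, where $\varepsilon>0$ is a small constant, and let $\Lambda_i=g_ig\Lambda_0$ (we now use $\Lambda_i$, $1\le i\le 6$, for the vertices, with indices mod $6$). Up to errors $O(\varepsilon\delta+\delta^2)$, in the lattice $\Lambda_i$ we have
\[ x_w=e+\sigma e_*,\qquad x_v=e',\qquad y_w=(1+\sigma')e'',\qquad y_{v'}=(1-r\sigma')e''. \]
Hence \eqref{corner} holds at the vertex $(-1,-1)$ and at no other vertex. By Step 1, for $\delta$ small in terms of $R$,
\begin{equation}\label{monodromy}
\sum_{\text{steps in }U^-}\big(\Sigma(\Lambda_{i+1})-\Sigma(\Lambda_i)\big)=\xi(c).
\end{equation}

\noindent\textbf{Step 3: the coboundary equation.} Each set $g_iB_{\varepsilon\delta}$ occupies a proportion $\gg1$ of a ball $B_{C\delta}$. By Lemma \ref{stable} we can choose $R$, independently of $\delta$, so that the following holds for at least half of all $g\in B_{\varepsilon\delta}$. For every step in $U^-$ the itineraries of $a^j\Lambda_i$ and $a^j\Lambda_{i+1}$ agree for all $j\ge R$, and for every step in $U^+$ they agree for all $j\le-R$. Fix this $R$, then fix $\delta$ small enough for \eqref{monodromy}, and consider such $g$.

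For a step $u\in U^-$, the hypothesis shows that $H(a^j\Lambda_{i+1})-H(a^j\Lambda_i)$ does not depend on $j\ge R$. It also tends to $0$ in measure, since $a^jua^{-j}\to I$ and translations are continuous in measure. Hence $H(a^R\Lambda_{i+1})=H(a^R\Lambda_i)$ for a.e.\ such $g$. Similarly, $H(a^{-R}\Lambda_{i+1})=H(a^{-R}\Lambda_i)$ for every step in $U^+$. Since $\Sigma=H\circ a^R-H\circ a^{-R}+\mathrm{const}$, the total change of $H\circ a^{-R}$ along the closed path equals minus the left-hand side of \eqref{monodromy}. Therefore $\xi(c)=0$, and $c\in V$ was arbitrary.

If $m=1$, then $n\ge2$. We exchange the two factors, the groups $U^\pm$ and the direction of time, choosing $e,e'\in\R^n$ so that $e$ has positive first coordinate. The sum in \eqref{monodromy} is then taken over the steps in $U^+$. These fix all $y$-parts and hence all signs, and the rest of the argument is unchanged.
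\end{proof}

\section{The weighted operators}\label{operators}

\subsection{Preliminaries}

For $0<\rho\le1$, let $\cJ_\rho$ be the positive self-adjoint operator on $L^2(X)$ with $\|\cJ_\rho f\|_2^2=\|f\|_2^2+\rho^2\sum_i\|Y_if\|_2^2$. The norms $\|f\|_{H^\beta}=\|\cJ_1^\beta f\|_2$ interpolate between $L^2$ and $H^1$. For $0<\beta<1$ we have the usual description by differences,
\begin{equation}\label{differences}
\|\cJ_\rho^\beta f\|_2^2\asymp\sum_i\int_X\big\|t\mapsto f(\exp(t\rho Y_i)\Lambda)\big\|_{H^\beta(0,1)}^2\dd\mu(\Lambda),
\end{equation}
uniformly in $\rho$. This follows by real interpolation \cite{BB}. Indeed, mollification shows that $\inf_h\big(\|f-h\|_2+t\sum_i\|Y_ih\|_2\big)\asymp\sup_{g\in B_t}\|f\circ g-f\|_2$, and every element of $B_t$ is a product of elements $\exp(t_iY_i)$ with $t_i=O(t)$.

Fix a smooth probability density $\varphi$ supported in $[0,1]^{m\times n}$, and let
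\[ Pf(\Lambda)=\int\varphi(s)f(au(s)\Lambda)\dd s . \]
By \eqref{decay}, $Pf$ is small in $L^2$ if $f$ is smooth and has mean zero. The point of the next lemma is that no derivative is lost, although $a$ does not contract the neutral directions.

\begin{lem}\label{average} The norm of $P$ on $\{f\in H^1:\int f\dd\mu=0\}$ tends to $0$ as $T\to\infty$.
\end{lem}

\begin{proof} Let $f$ be a smooth vector with mean zero and $\|f\|_{H^1}=1$. All estimates below are uniform in $f$. For a test function $\psi$ on $\R^{m\times n}$, let $Q_\psi=\int\psi(s)\pi(u(-bs))\dd s$, so that $P=\pi(a^{-1})Q_\varphi$. For $Y$ in the Lie algebra,
\[ YPf=\pi(a^{-1})\int\varphi(s)\,\pi(u(-bs))\,\big(\mathrm{Ad}(au(s))Y\big)f\dd s . \]
Split $\mathrm{Ad}(u(s))Y$ into its lower left, block diagonal and upper right parts. They are polynomial in $s$, and $\mathrm{Ad}(a)$ multiplies them by $b^{-1}$, $1$ and $b$. The first part contributes $O(1/b)$. In the third part we integrate by parts in $s$, which absorbs the factor $b$ and gives a term $Q_\psi f$. It thus suffices to show that for fixed $\psi$ and fixed block diagonal $Z$,
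\begin{equation}\label{twoestimates}
\|Q_\psi f\|_2\to0\quad\text{and}\quad\|Q_\psi Zf\|_2\to0 .
\end{equation}

The block diagonal subalgebra is spanned by the elements $Z=[Y^+,Y^-]$, where $Y^+$ and $Y^-$ are matrix units in the upper right and lower left blocks. They satisfy $[Z,Y^\pm]=\pm\epsilon Y^\pm$ with $\epsilon\in\{0,2\}$. Let $U(t)=\pi(\exp(tY^+))$. By Minkowski's inequality we may average along lines parallel to $Y^+$ only. So let $Q_\psi=\int_\R\psi(t)U(bt)\dd t$, with $\psi$ in a bounded family of test functions on $\R$. Then
\[ \|Q_\psi h\|_2^2=\int\chi(t)\langle U(bt)h,h\rangle\dd t, \]
where $\chi$ is the autocorrelation of $\psi$. The first claim in \eqref{twoestimates} now follows from \eqref{decay}.

For the second claim, write $U=U(t)$ and $U'=Y^+U$. The commutation relations give
\[ UY^--Y^-U=tZU-\frac{\epsilon t^2}2U',\qquad ZU=UZ+\epsilon tU',\qquad Y^-Z=ZY^-+\epsilon Y^- . \]
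The first two yield $tUZ=UY^--Y^-U-\frac{\epsilon t^2}2U'$. The last two, and skew-adjointness, yield
\[ -\langle Y^-Uf,Zf\rangle=-\langle UZf,Y^-f\rangle-\epsilon t\langle U'f,Y^-f\rangle+\epsilon\langle Uf,Y^-f\rangle . \]
Therefore
\begin{multline*}
t\Big(\langle UZf,Zf\rangle+\frac{\epsilon t}2\langle U'f,Zf\rangle+\epsilon\langle U'f,Y^-f\rangle\Big)\\
=\langle UY^-f,Zf\rangle-\langle UZf,Y^-f\rangle+\epsilon\langle Uf,Y^-f\rangle .
\end{multline*}
The right-hand side is $O(1)$, and the expression in parentheses is $O(1)$ for $|t|\le1$. Hence that expression is $O(1/(1+|t|))$ for all $t$. Replace $t$ by $bt$, integrate against $\chi$, and integrate the two terms containing $U'$ by parts. This gives
\[ \|Q_\psi Zf\|_2^2\ll\|Q_{(t\chi)'}f\|_2+\frac{\log b}b , \]
which tends to $0$ by the first claim.
\end{proof}

\subsection{A spectral gap}\label{gapsection}

Let $s_1,s_2,\dots$ be independent with density $\varphi$, and let $\Theta=\sum_{j\ge1}b^{1-j}s_j$. Define the commuting positive operators
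\[ A_kf(\Lambda)=\EE f(u(b^{-k}\Theta)\Lambda),\qquad k\ge0 . \]
Put $\alpha=1/10$ and
\[ \|f\|_{(\rho)}^2=\sum_{k\ge0}b^{-4\alpha k}\|\cJ_\rho^\alpha A_kf\|_2^2,\qquad\|f\|_\cB=\|f\|_{(1)},\qquad\|f\|_{\wk}^2=\sum_{k\ge0}b^{-4\alpha k}\|A_kf\|_2^2 . \]
Let $\cB$ be the completion of $\{f\in L^2:\|f\|_\cB<\infty\}$. It is a Hilbert space, and the functionals $f\mapsto\langle A_kf,h\rangle$, $h\in L^2$, separate its points. All estimates may be checked on the dense subspace of functions. We have $|\int f\dd\mu|\le\|f\|_{\wk}\le\|f\|_\cB$, and \eqref{differences} gives $\|f\|_\cB\ll\|f\|_{H^\alpha}\ll\|f\|_*$.

For $\omega\in\mathbb C^V$ define
\[ w_\omega(\Lambda)=\prod_{k\le N(\Lambda)}\omega(c(\Lambda^{(k)})),\qquad L_\omega f=w_\omega\cdot(f\circ a). \]
We write $Lf=f\circ a$ for the operator corresponding to $\omega\equiv1$.

\begin{thm}\label{gap} If $T$ is large enough, then the following hold.
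\begin{enumerate}
\item[(i)] We have $\|Lf\|_\cB\le\frac12\|f\|_\cB$ whenever $\int f\dd\mu=0$.
\item[(ii)] Multiplication by a tame function is bounded on $\cB$. In particular, $L_\omega$ is a polynomial in $\omega$ whose coefficients are bounded operators on $\cB$.
\item[(iii)] If $|\omega(c)|=1$ for all $c$ and $\omega\not\equiv1$, then the spectral radius of $L_\omega$ on $\cB$ is less than $1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (i)] From $au(s)=u(bs)a$ and $\Theta=s_1+b^{-1}\Theta'$, where $\Theta'$ is an independent copy of $\Theta$, we get
\begin{equation}\label{shift}
A_{k+1}L=LA_k\quad\text{and}\quad A_0L=PA_0 .
\end{equation}
Both $L$ and $P$ have norm $1$ on $L^2$, and $L$ has norm $O(b)$ on $H^1$. By interpolation and Lemma \ref{average}, $L$ has norm $O(b^\alpha)$ on $H^\alpha$, and $P$ has norm $o(1)$ on the mean zero part of $H^\alpha$. For $f$ of mean zero,
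\[ \|Lf\|_\cB^2=\|PA_0f\|_{H^\alpha}^2+\sum_{k\ge0}b^{-4\alpha(k+1)}\|LA_kf\|_{H^\alpha}^2\le\big(o(1)+O(b^{-2\alpha})\big)\|f\|_\cB^2 . \]
We fix $T$ once and for all so that the last factor is at most $1/4$.
\end{proof}

The other two parts rest on a multiplier estimate.

\begin{lem}\label{multiplier} Let $w$ be a tame function with $|w|\le1$, let $W=\prod_{l=1}^jw\circ a^{-l}$ and $\rho=b^{-j}$. Then, uniformly in $j\ge1$,
\[ \|Wf\|_{(\rho)}\ll j\|f\|_{(\rho)}\quad\text{and}\quad\|Wf\|_{\wk}\ll j\|f\|_{\wk}. \]
Further, $|\int fh\dd\mu|\ll\|f\|_{\wk}\|h\|_*$ for all $f,h$.
\end{lem}

\begin{proof} Let $\Omega$ be the probability space carrying $(s_k)$, and lift $f$ to the function $\tilde f=f(u(\Theta)\Lambda)$ on $\Omega\times X$. Norms without a subscript are $L^2$ norms. Let $\EE_k$ be the conditional expectation given $s_1,\dots,s_k$ and $\Lambda$, let $\Delta_0=\EE_0$ and $\Delta_k=\EE_k-\EE_{k-1}$, and put $\cK=\sum_kb^k\Delta_k$. This operator commutes with $\cJ_\rho$, which acts in the variable $\Lambda$.

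With $\Theta_k=\sum_{i\le k}b^{1-i}s_i$ we have $\EE_k\tilde f=(A_kf)(u(\Theta_k)\Lambda)$. Translation by the bounded element $u(\Theta_k)$ changes Sobolev norms by a bounded factor. By the orthogonality of the $\Delta_k$,
\begin{equation}\label{lift}
\|f\|_{(\rho)}\asymp\|\cK^{-2\alpha}\cJ_\rho^\alpha\tilde f\|,\qquad\|f\|_{\wk}\asymp\|\cK^{-2\alpha}\tilde f\| .
\end{equation}
Since $\|\Delta_{k+1}\tilde h\|\le\|\tilde h-\EE_k\tilde h\|\ll b^{-k/2}\|h\|_*$, we have $\|\cK^{2\alpha}\tilde h\|\ll\|h\|_*$. The last claim of the lemma follows by the Cauchy--Schwarz inequality.

We show that multiplication by $\tilde W$ has norm $O(j)$ with respect to each of the norms $\|\cJ_\rho^{2\alpha}\cdot\|$ and $\|\cK^{-4\alpha}\cdot\|$. Its norm on $L^2$ is at most $1$. As $\cK$ and $\cJ_\rho$ commute, complex interpolation and \eqref{lift} then finish the proof.

\medskip\noindent\textbf{The first norm.} Fix $\Theta$. For $l\le j$, the matrix $\rho\,\mathrm{Ad}(a^{-l}u(\Theta))Y_i$ is nilpotent and bounded. By tameness, $t\mapsto W(u(\Theta)\exp(t\rho Y_i)\Lambda)$ is a step function on $[0,1]$ with $O(j)$ jumps, uniformly in $\Lambda$. By Strichartz's theorem \cite{ST}, indicators of intervals are uniformly bounded multipliers on $H^\beta(0,1)$ for $\beta<1/2$. The claim follows from \eqref{differences} with $\beta=2\alpha$.

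\medskip\noindent\textbf{The second norm.} By duality we may use $\|\cK^{4\alpha}\cdot\|$ instead, and we may fix $\Lambda$. Since $a^{-1}$ contracts $U^+$, the discontinuities of $s\mapsto W(u(s)\Lambda)$ on $[0,2]^{m\times n}$ lie in $O(j)$ algebraic hypersurfaces of bounded degree. Let $\Omega_k$ be the event that $\Theta_k$ is within distance $Cb^{-k}$ of one of them. Outside $\Omega_k$ we have $\tilde W=\EE_k\tilde W$. For $i<k$, given $s_1,\dots,s_i$, the point $\Theta_k$ has density $O(b^{imn})$ on a ball of radius $O(b^{-i})$. Hence \eqref{tube} gives
\[ \PP(\Omega_k\mid s_1,\dots,s_i)\ll jb^{i-k}, \]
which is also trivially true for $i=k$. For any $F\in L^2(\Omega)$ we obtain
\[ \begin{split} \|\Delta_{k+1}(\tilde WF)\|&\le\|F-\EE_kF\|+\sum_{i\le k}\|(\tilde W-\EE_k\tilde W)\Delta_iF\|\\ &\ll\sum_{i>k}\|\Delta_iF\|+\sqrt j\sum_{i\le k}b^{(i-k)/2}\|\Delta_iF\| . \end{split} \]
Also $\|\Delta_0(\tilde WF)\|\le\|F\|$. As $0<4\alpha<1/2$, Young's inequality for sequences gives $\|\cK^{4\alpha}(\tilde WF)\|\ll\sqrt j\,\|\cK^{4\alpha}F\|$.
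\end{proof}

\begin{proof}[Proof of Theorem \ref{gap} (ii) and (iii)] If $w$ is tame, then so is $w\circ a$. Thus (ii) follows from the case $j=1$ of Lemma \ref{multiplier}, and the tameness of $\cI$.

Now let $|\omega|\equiv1$. We have $L_\omega^jf=L^j(Wf)$, with $W$ as in Lemma \ref{multiplier} for $w=w_\omega$. The spectral theorem gives $\|f\|_\cB\le\rho^{-\alpha}\|f\|_{(\rho)}\ll\|f\|_\cB+\rho^{-\alpha}\|f\|_{\wk}$. Together with (i) and Lemma \ref{multiplier}, this yields
\begin{equation}\label{LY}
\|L_\omega^jf\|_\cB\ll2^{-j}\|Wf\|_\cB+\|Wf\|_{\wk}\ll j2^{-j}\|f\|_\cB+jb^{\alpha j}\|f\|_{\wk}.
\end{equation}

Since $X$ is not compact, the weak norm needs a further argument. By \eqref{shift}, $A_kL^j$ equals $L^jA_{k-j}$ for $k\ge j$, and $L^kP^{j-k}A_0$ for $k<j$. Hence $\|L^jf\|_{\wk}\ll\|f\|_{\wk}$, and so $\|L_\omega^jf\|_{\wk}\ll j\|f\|_{\wk}$. By interpolation, $\|h-A_Kh\|_2\ll b^{-\alpha K}\|h\|_{H^\alpha}$. As the $A_k$ commute, it follows that
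\[ \|L_\omega^j(f-A_Kf)\|_{\wk}\ll jb^{-\alpha K}\|f\|_\cB . \]
For the remaining part we use positivity. By \eqref{differences}, taking absolute values is bounded on $H^\alpha$. Thus (i) gives
\[ \|L_\omega^jA_Kf\|_{\wk}\le\big\|L^j|A_Kf|\big\|_{\wk}\ll2^{-j}b^{2\alpha K}\|f\|_\cB+\|A_Kf\|_1 . \]
Take $K=\lfloor\varepsilon j\rfloor$, where $b^{2\alpha\varepsilon}<2$. We obtain
\begin{equation}\label{weak}
\|L_\omega^jf\|_{\wk}\le\delta_j\|f\|_\cB+C\|A_{\lfloor\varepsilon j\rfloor}f\|_1,\qquad\delta_j\to0 .
\end{equation}

By \eqref{LY} there is a $j$ with $\|L_\omega^jf\|_\cB\le\frac14\|f\|_\cB+C\|f\|_{\wk}$. Iterating this $l$ times,
\[ \|L_\omega^{lj}f\|_\cB\le4^{-l}\|f\|_\cB+C\sum_{i<l}4^{i+1-l}\|L_\omega^{ij}f\|_{\wk}. \]
By \eqref{weak}, for large $l$ the right-hand side is at most $\frac12\|f\|_\cB$ plus a finite linear combination of the seminorms $\|A_Kf\|_1$. These seminorms are compact, because $H^\alpha(X)$ embeds compactly into $L^1(X)$ by Rellich's theorem and the finiteness of $\mu$. Hence the essential spectral radius of $L_\omega$ is less than $1$, see \cite{HH}.

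Suppose that the spectrum contains a point $\lambda_0$ with $|\lambda_0|\ge1$. Then $\lambda_0$ is a pole of the resolvent. There are thus $f\in L^2\cap\cB$, $h\in L^2$ and $k$ such that
\[ \lambda\mapsto\langle A_k(\lambda-L_\omega)^{-1}f,h\rangle \]
has a pole at $\lambda_0$. The operator $L_\omega$ also acts unitarily on $L^2$. The displayed function agrees with its $L^2$ counterpart for large $|\lambda|$, hence for all $|\lambda|>1$. Therefore $|\lambda_0|=1$, and a spectral measure of $L_\omega$ on $L^2$ has an atom at $\lambda_0$. In other words, $L_\omega$ has an eigenfunction in $L^2$. By the ergodicity of $a$ it has constant modulus, so we may write it as $e^{-iH}$. With $\omega=e^{i\xi}$, we get $\Phi_\xi=H\circ a-H+\mathrm{const}$ modulo $2\pi$. Proposition \ref{aperiodic} now gives $\omega\equiv1$, which proves (iii).
\end{proof}

\section{The sequence $D_k$}\label{sequence}

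\subsection{Random lattices}

For an admissible $f$ and $\xi\in\R^V$, let
\[ F_k(\Lambda)=f(\Lambda^{(k)})\exp\Big(i\sum_{j=1}^k\xi(c(\Lambda^{(j)}))\Big), \]
with $F_k=0$ if there is no $k$th visit. Theorems \ref{main} and \ref{mixing} only require $\xi=0$.

By Theorem \ref{gap} and perturbation theory \cite{HH}, for $\omega$ near $1$ the operator $L_\omega$ has a simple eigenvalue $\lambda(\omega)$, analytic in $\omega$, and the rest of its spectrum lies in the disc of radius $2/3$. At $\omega\equiv1$ the eigenvalue is $1$, and the spectral projection is $f\mapsto\int f\dd\mu$. The standard formulas for the derivatives give
\begin{equation}\label{eigenvalue}
\log\lambda(e^{i\xi})=i\gamma\bar\xi-\tfrac12\mathcal Q(\xi)+O(|\xi|^3).
\end{equation}
Here $\bar\xi$ is the mean of $\xi$ on $V$, so that $\gamma\bar\xi=\int\Phi_\xi\dd\mu$, and $\mathcal Q$ is the quadratic form
\[ \mathcal Q(\xi)=\lim_{j\to\infty}\frac1j\mathrm{Var}_\mu\Big(\sum_{l<j}\Phi_\xi\circ a^l\Big). \]
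Since $\gamma>0$, for small $\xi$ the equation $\lambda(ze^{i\xi})=1$ has a unique solution $z=\zeta(\xi)$ near $1$. This solution is simple and analytic in $\xi$, and $\zeta(0)=1$.

\begin{prop}\label{smooth} Let $\|h\|_*<\infty$.
\begin{enumerate}
\item[(i)] Uniformly for $\xi$ in a neighborhood of $0$,
\[ \int F_kh\dd\mu=\beta\,\zeta(\xi)^{-k}+O(e^{-\kappa k}\|h\|_*), \]
where $\beta=\beta(\xi,f,h)$ does not depend on $k$. For $\xi=0$ we have $\beta=\int f\dd\nu_S\int h\dd\mu$.
\item[(ii)] Uniformly for $\xi$ in a compact set containing no function that is constant modulo $2\pi$, we have $\int F_kh\dd\mu=O(e^{-\kappa k}\|h\|_*)$.
\end{enumerate}
\end{prop}

\begin{proof} Let $\Psi_z=\sum_{k\le N}z^kF_k$. By Lemma \ref{tame} it is a polynomial in $z$ whose coefficients have bounded norm $\|\cdot\|_*$, and hence lie in $\cB$. Sort the visits to $S$ according to the interval $(jT,(j+1)T]$ in which they occur. For $|z|<1$ this gives
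\[ \mathcal G(z):=\sum_{k\ge1}z^k\int F_kh\dd\mu=\sum_{j\ge0}\int(L_{ze^{i\xi}}^j\Psi_z)\,h\dd\mu . \]
By Lemma \ref{multiplier}, integration against $h$ is a functional on $\cB$ of norm $O(\|h\|_*)$. Wherever the spectral radius of $L_{ze^{i\xi}}$ is less than $1$, we therefore have
\begin{equation}\label{resolvent}
\mathcal G(z)=\int\big((1-L_{ze^{i\xi}})^{-1}\Psi_z\big)\,h\dd\mu .
\end{equation}

In case (ii), Theorem \ref{gap} and compactness show that the right-hand side is holomorphic and $O(\|h\|_*)$ in a fixed annulus around the unit circle. In case (i) it is meromorphic in such an annulus, with at most a simple pole at $\zeta(\xi)$, and it is $O(\|h\|_*)$ on the outer boundary. In both cases \eqref{resolvent} holds on a nonempty open set, so it continues $\mathcal G$ to a disc of radius greater than $1$. The estimates follow from Cauchy's formula.

For $\xi=0$, \eqref{eigenvalue} gives $1-\lambda(z)\sim\gamma(1-z)$. The principal part of $\mathcal G$ at $z=1$ is thus
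\[ \frac{\int\Psi_1\dd\mu\int h\dd\mu}{\gamma(1-z)}, \]
and \eqref{induced} gives the value of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}] We may assume that $f$ and $h$ are admissible. By \eqref{induced}, with $\xi=0$,
\[ \int_S(f\circ\cR^k)\,h\dd\nu_S=\frac1\gamma\sum_{l\ge1}\int_XF_{k+l}\,h_l\dd\mu . \]
There are $O(1)$ nonzero terms, and $\|h_l\|_*\ll1$ by Lemma \ref{tame}. Apply Proposition \ref{smooth} (i) to each term, and use \eqref{induced} again.
\end{proof}

\subsection{Random matrices}

The distribution of $\Lambda_\theta$ is singular with respect to $\mu$. We use Margulis's thickening argument \cite{KM1}, but only after a time proportional to $k$. Thickening at time $0$ could change the index $k$ with a probability that is not small.

Let $f=\one_A\circ D$, and let $G_k=\one_A(D_k)\exp\big(i\sum_{j=1}^k\xi(c_j)\big)$.

\begin{lem}\label{thicken} Let $\varepsilon>0$ be small, let $K$ be large, and let $J=\lfloor\varepsilon K\rfloor$. There are functions $h_l$, $0\le l\le CJ$, with $\|h_l\|_*\le e^{CJ}$, such that for all $K\le k\le2K$,
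\[ \EE G_k=\sum_l\int F_{k-l}\,h_l\dd\mu+O(e^{-\kappa\varepsilon K}), \]
uniformly in $\xi$. If $\xi=0$, then $\sum_l\int h_l\dd\mu=1$. The constants $C$ and $\kappa$ do not depend on $\varepsilon$, on $A$ or on the density of $\theta$.
\end{lem}

\begin{proof} Let $P^-$ be the group of block lower triangular matrices in $G$. For $p\in P^-\cap B_\delta$ we have $a^jpa^{-j}\in B_{C\delta}$ for all $j\ge0$. Let $w$ be the tame map which records $\cI$ and all the $f_k$, and write $E_\delta=E_\delta(w)$. We start with two estimates.

The first is
\begin{equation}\label{boundary}
\PP(a^j\Lambda_\theta\in E_\delta)\ll\delta+\delta^{-C}e^{-\kappa j}.
\end{equation}
Indeed, if $a^j\Lambda_\theta\in E_\delta$, then $a^jp\Lambda_\theta\in E_{C\delta}$ for all $p\in P^-\cap B_\delta$. Average over $p$ with a smooth bump function, and majorize the density of $\theta$ by a smooth compactly supported function. The probability is then at most $\int(\psi\circ a^j)h\dd\mu$, where $\psi$ is a mollified majorant of $\one_{E_{C\delta}}$, $\int h\dd\mu\ll1$, and the $H^1$ norms of $\psi$ and $h$ are $O(\delta^{-C})$. Lemma \ref{tame} gives $\int\psi\dd\mu\ll\delta$, and \eqref{boundary} follows from \eqref{decay}.

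The second is
\begin{equation}\label{enough}
\PP(t_{2K}>K^3T)\ll K^3e^{-K}.
\end{equation}
For small $\eta$ and $t\ge0$, there are $O(\eta^ne^{mnt})$ nonzero integer vectors $q$ with $\|q\|<\eta e^{mt}$. For each of them, $\theta q$ is within $\eta e^{-nt}$ of $\Z^m$ with probability $O(\eta^me^{-mnt})$. Hence $\PP(\lambda_1(a_t\Lambda_\theta)<\eta)\ll\eta^d$. Outside an event of probability $O(K^3e^{-K})$, we thus have $\lambda_1(a_t\Lambda_\theta)\ge e^{-K}$ throughout $[0,K^3T]$. The gaps between visits to $S$ in this interval are then $O(K)$, which proves \eqref{enough}.

Now let $\delta=e^{-\kappa'J}$, with $\kappa'>0$ so small that the right-hand side of \eqref{boundary} is $O(\delta)$ for all $j\ge J$. Let $l(\theta)$ be the number of indices $k$ with $t_k\le JT$, and let $\phi(\theta)=\exp\big(i\sum_{k\le l(\theta)}\xi(c_k)\big)$. Since $t_1$ is bounded below, both are determined by the itineraries $\cI(a^j\Lambda_\theta)$ with $-C\le j<J$. In particular $l(\theta)\le CJ<K$, and
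\[ G_k=\phi(\theta)\,F_{k-l(\theta)}(a^J\Lambda_\theta). \]

Let $g$ be independent of $\theta$, with a smooth bump function on $B_\delta$ as its density. Define $h_l$ by
\[ \int Fh_l\dd\mu=\EE\big(\one_{\{l(\theta)=l\}}\,\phi(\theta)\,F(ga^J\Lambda_\theta)\big)\quad\text{for all bounded }F . \]
The injectivity radius at $a^J\Lambda_\theta$ is at least $e^{-CJ}$, so $\|h_l\|_{H^1}\le e^{CJ}$. If $\xi=0$, then the integrals of the $h_l$ add up to $1$.

Write $g=pu(s)$ with $p\in P^-\cap B_{C\delta}$ and $s=O(\delta)$. Then $ga^J\Lambda_\theta=pa^J\Lambda_{\theta'}$, where $\theta'=\theta+b^{-J}s$. Apply tameness and \eqref{tube} on cubes of side $b^{-j}$. This shows that $\cI(a^j\Lambda_\theta)\ne\cI(a^j\Lambda_{\theta'})$ with probability $O(\delta b^{j-J})$. Summing over $-C\le j<J$, we may replace $l(\theta),\phi(\theta)$ by $l(\theta'),\phi(\theta')$ at a cost of $O(\delta)$. Given $g$, the distributions of $\theta'$ and $\theta$ differ by $O(\delta)$ in total variation. Hence
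\[ \sum_l\int F_{k-l}\,h_l\dd\mu=\EE\big(\phi(\theta)\,F_{k-l(\theta)}(pa^J\Lambda_\theta)\big)+O(\delta). \]
Removing $p$ does not change the integrand unless $t_{2K}>K^3T$, or $a^j\Lambda_\theta\in E_{C\delta}$ for some $J\le j\le K^3$. By \eqref{boundary} and \eqref{enough}, this has probability $O(K^3\delta+K^3e^{-K})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Apply Lemma \ref{thicken} with $\xi=0$ and $K=k$, and apply Proposition \ref{smooth} (i) to each term. This gives
\[ \PP(D_k\in A)=\nu(A)+O\big(e^{C\varepsilon k-\kappa k}+e^{-\kappa\varepsilon k}\big), \]
and it remains to fix a small $\varepsilon$. The set $A$ entered the estimates only through its complexity. The claim about the residues was proved in Section \ref{lattices}.
\end{proof}

\section{Limit laws for the residues}\label{limitlaws}

\begin{proof}[Proof of Theorem \ref{llt}] We first show that $\mathcal Q$ is positive definite on $\R^V$. By Theorem \ref{gap} (i) and Lemma \ref{multiplier}, the correlations of $\Phi_\xi$ decay exponentially. If $\mathcal Q(\xi)=0$, then the Birkhoff sums of $\Phi_\xi-\gamma\bar\xi$ are bounded in $L^2$. A weak limit point of their Ces\`aro means shows that $\Phi_\xi-\gamma\bar\xi$ is a coboundary. Proposition \ref{aperiodic} then gives $\xi=0$.

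Solving $\lambda(\zeta e^{i\xi})=1$ by means of \eqref{eigenvalue}, we find
\begin{equation}\label{zeta}
\zeta(\xi)^{-1}=\exp\Big(i\bar\xi-\frac{\mathcal Q(\xi-\bar\xi)}{2\gamma}+O(|\xi|^3)\Big).
\end{equation}
Identify $\R^{V'}$ with $\{\xi\in\R^V:\xi(c_*)=0\}$. On this space the form $\mathcal Q(\xi-\bar\xi)/\gamma$ is positive definite. Let $\mathfrak g$ be the centered Gaussian density with this covariance form.

The characteristic function of $Z_k$ is $\chi_k(\xi)=\EE G_k$, with $A$ the whole space. Lemma \ref{thicken} and Proposition \ref{smooth} (ii) show that $\chi_k$ tends to $0$ exponentially fast, uniformly on compact subsets of $[-\pi,\pi]^{V'}\setminus\{0\}$. For $\xi$ near $0$, Lemma \ref{thicken} and Proposition \ref{smooth} (i) give
\[ \chi_k(\xi)=\beta_K(\xi)\,\zeta(\xi)^{-k}+O(e^{-\kappa K}),\qquad K\le k\le2K, \]
where $\beta_K$ does not depend on $k$. Shrink the neighborhood so that $|\zeta|^2\le e^{\kappa/2}$. Then $\zeta^k\chi_k-\zeta^K\chi_K=O(e^{-\kappa K/2})$ for $K\le k\le2K$. Hence $\zeta^k\chi_k$ converges uniformly near $0$ to a continuous function, whose value at $0$ is $1$.

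By \eqref{zeta}, for every fixed $\xi\in\R^{V'}$,
\[ e^{-i\sqrt k\,\bar\xi}\,\chi_k(\xi/\sqrt k)\to\exp\Big(-\frac{\mathcal Q(\xi-\bar\xi)}{2\gamma}\Big), \]
and the left-hand side is $O(e^{-\kappa|\xi|^2})$ for $|\xi|\le\kappa\sqrt k$. The theorem now follows from the inversion formula
\[ \PP(Z_k=\ell)=(2\pi)^{-|V'|}\int_{[-\pi,\pi]^{V'}}\chi_k(\xi)e^{-i\langle\xi,\ell\rangle}\dd\xi \]
and dominated convergence.
\end{proof}

\end{document}
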